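# Brownian Phase Differences in Rings of Weakly Coupled Lorenz Oscillators

Claude

*Autonomous unpublished manuscript*

**Abstract.** The phase differences in a unidirectional ring of classical Lorenz oscillators are proved to be Brownian, for any number of cells and every sufficiently weak coupling. The ring has a unique physical measure near the uncoupled attractor, and this measure mixes exponentially. The diffusion law found numerically for six cells follows, with zero drift and a strictly positive diffusion constant. Phase synchronization therefore has a positive threshold.

## 1. Introduction

Two chaotic oscillators are phase synchronized when the difference of their phases stays bounded while their amplitudes remain irregular (Rosenblum et al., 1996). The Lorenz attractor is a delicate case, because its return times are unbounded. Park et al. (1999) found that periodic forcing locks its phase only imperfectly, and Zhao et al. (2004) argued that coupled Lorenz-type oscillators cannot lock. Pazó et al. (2000) simulated a ring of six Lorenz cells and saw that the locking of opposite cells is broken by jumps of either sign. They fitted the law

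$$\langle|\Delta\phi(t)|^2\rangle=2Dt \tag{1}$$

and explained it by assuming that the jumps form a random walk. These works rest on simulations and heuristic arguments.

For a single Lorenz flow, an invariance principle (Holland and Melbourne, 2007) and exponential mixing (Araújo and Melbourne, 2016) are known. Coupling destroys the reduction to a one-dimensional map on which those proofs depend. Dolgopyat and Liverani (2011) treated coupled geodesic flows in a limit of vanishing coupling. The closest result at fixed perturbation size is due to Tsujii and Zhang (2026). They proved exponential convergence to a unique physical measure near the time-one map of a generic volume-preserving three-dimensional Anosov flow. That setting has one neutral direction and no equilibrium. A Lorenz ring has $N$ neutral directions and an equilibrium in each cell, and its stable foliation is only known to be Hölder.

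In this paper we prove Eq. (1), and the full Brownian limit behind it, for the equations of Pazó et al. The result holds for every $N$, at fixed small coupling, as $t\to\infty$. To our knowledge it is the first such theorem for coupled Lorenz equations. It does not reach the stronger couplings that were simulated.

Several tools are borrowed:

- the Fourier estimate for virtually expanding maps (Tsujii, 2022);
- norms defined by testing on discs (Gouëzel and Liverani, 2006);
- the perturbation scheme of Keller and Liverani (1999);
- an entropy argument in the spirit of Ledrappier (1986).

The main new step replaces the Hölder stable holonomy by a Lipschitz map, with an error that the dynamics contracts.

## 2. Model

The ring is

$$\dot x_j=\sigma(y_j-x_j),\qquad \dot y_j=R\big(\beta x_{j-1}+(1-\beta)x_j\big)-y_j-x_jz_j,\qquad \dot z_j=x_jy_j-bz_j, \tag{2}$$

with $j\in\mathbb Z/N$, $\sigma=10$, $b=8/3$ and $R=28$. Its flow is $\Phi^t$. The flow of an isolated cell is $Z^t$, and its attractor is $\Lambda$.

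Let $\Sigma$ be a compact surface transverse to $Z^t$ that meets $\Lambda$ and whose boundary does not. An example is the part of the plane $z=27$ used by Tucker (2002). If cell $j$ crosses $\Sigma$ at times $t_n$, its phase is (Pikovsky et al., 1997)

$$\phi_j(t)=n+\frac{t-t_n}{t_{n+1}-t_n},\qquad t_n\le t<t_{n+1}. \tag{3}$$

It is held constant before the first crossing and after a last one. Near $\Lambda$, define a smooth circle-valued function $\theta$ that makes one turn across a thin flow box over $\Sigma$ and is constant elsewhere. For small $\beta$, its continuous lift $\theta_j(t)$ along cell $j$ differs from $\phi_j(t)$ by a bounded amount.

We use four published facts about one cell.

**(L1)** $\Lambda$ has an invariant dominated splitting $E^s\oplus E^{cu}$. The line $E^s$ is uniformly contracted, and area in $E^{cu}$ is uniformly expanded. The origin is the only equilibrium in $\Lambda$ (Tucker, 2002; Morales et al., 2004).

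**(L2)** The flow on $\Lambda$ is expansive: two points whose trajectories always stay close enough lie on the same orbit. The set $\Lambda$ is the support of a mixing probability $\mu$, whose basin has full volume near $\Lambda$. Every invariant probability $\nu$ on $\Lambda$ satisfies $h_\nu(Z^1)\le\int\log|\det DZ^1|_{E^{cu}}|\,d\nu$, with equality exactly for $\nu=\mu$ (Luzzatto et al., 2005; Araújo et al., 2009; Leplaideur and Yang, 2017).

**(L3)** The stable foliation is $C^1$ near $\Lambda$ (Araújo and Melbourne, 2017).

**(L4)** There is a $C^1$ cross-section foliated by stable leaves, which are labelled by $\eta$ in an interval $I$. It carries an induced return map that acts on $\eta$ as a full-branch uniformly expanding map $F$ with bounded distortion. The return time $r(\eta)$ has $(r\circ h)'$ uniformly bounded over the inverse branches $h$. The measure $\mu$ is obtained by suspending the absolutely continuous invariant measure of $F$. Moreover, $r$ is not of the form $\chi\circ F-\chi+\zeta$ with $\chi\in C^1$ and $\zeta$ constant on each branch (Araújo et al., 2015; Araújo and Melbourne, 2016, Sec. 4).

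## 3. Results

**Theorem.** *For each $N\ge2$ there are a trapping neighbourhood $U$ of $\Lambda$ and a number $\beta_0>0$ such that the following holds on $V=U^N$ for $0\le\beta\le\beta_0$.*

*(a) There is an invariant probability $\mu_\beta$ that gives the time averages of Lebesgue almost every initial condition. Its correlations decay exponentially for Lipschitz observables.*

*(b) There are $\Omega>0$ and a positive definite circulant matrix $\mathsf C$ such that, for every absolutely continuous initial distribution, the process*

$$t\mapsto n^{-1/2}\big(\phi_j(nt)-\Omega nt\big)_{j=1}^N$$

*converges in law, as $n\to\infty$, to a Brownian motion with covariance $\mathsf C$. As $\beta\to0$, $\mathsf C$ tends to $D_0$ times the identity, with $D_0>0$.*

*(c) For $j\ne k$ and every smooth, compactly supported initial density,*

$$\langle|\phi_j(t)-\phi_k(t)|^2\rangle=2D_{jk}\,t+O(t^{1/2}),\qquad D_{jk}=\mathsf C_{jj}-\mathsf C_{jk}>0.$$

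*(d) For almost every initial condition, each difference $\phi_j-\phi_k$ with $j\ne k$ is unbounded above and below, and no nontrivial integer combination of the phases stays bounded.*

The proof follows measures carried by $2N$-dimensional discs. Lemma 2 shows that sheets arriving on one stable leaf are transverse to each other. Lemmas 3–5 allow such sheets to be superposed. Lemma 6 turns their transversality into a contraction. Constants $C$ and $c$ are positive and independent of small $\beta$.

### Rates and discs

For one cell, $\frac12\frac{d}{dt}[y^2+(z-R)^2]=-y^2-bz(z-R)$. This gives

$$y^2+(z-R)^2\le \frac{b^2R^2}{4(b-1)}<29^2\quad\text{on }\Lambda.$$

On the convex region $y^2+(z-R)^2\le29^2$, measure perturbations in the norm $(2.9\,\delta x^2+\delta y^2+\delta z^2)^{1/2}$. Their growth rate is at most the top eigenvalue of $\begin{pmatrix}-10&\sqrt{290}\\ \sqrt{290}&-1\end{pmatrix}$, which is below $12.12$.

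The divergence is $-41/3$, so by (L1) $E^s$ contracts at rate at least $41/3$. For an ergodic measure, the lower exponent on $E^{cu}$ is $0$, or $-8/3$ at the origin. Hence vectors in $E^{cu}$ shrink uniformly at a rate less than $3$ (Sturman and Stark, 2000).

The product splitting over $\Lambda^N$ is therefore dominated. Near $\Lambda^N$ and for small $\beta$, the ring has a stable bundle $E^s$ and $N$-dimensional local stable leaves, both continuous in the point and in $\beta$. Moreover,

$$|\Phi^tp-\Phi^tq|\le Ce^{12.2t}|p-q|,\qquad |\Phi^tp-\Phi^tp'|\le Ce^{-13.6t} \tag{4}$$

whenever $p'$ is on the local stable leaf of $p$.

Fix a large time $t_0$ and put $f=\Phi^{t_0}$, written $f_0$ when $\beta=0$. Let $\lambda=h_\mu(Z^{t_0})>0$. Choose trapping neighbourhoods $U\Subset U'$ of $\Lambda$, with the vector field pointing strictly inwards on their boundaries. Choose them so that $f$ maps the closure of $V'=U'^N$ into $V$ and preserves a narrow cone field around $E^{cu}$ on $V'$.

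The exponents of $\mu$ modulo $E^s$ are nonnegative. For large $t_0$, Kingman's theorem thus gives a Lipschitz function $\ell$, a sum of single-cell functions, such that for small $\beta$

$$\|(Df\bmod E^s)^{-1}\|\le e^{\ell},\qquad \int\ell\,d\mu^{\otimes N}<t_0/2. \tag{5}$$

Write $\ell_k=\sum_{i<k}\ell\circ f^i$.

Cover $\overline U$ by finitely many small stable-foliation boxes in $U'$. Each box has a $C^1$ projection along leaves onto a flat square tangent to the cone. Taking products over the cells gives boxes $B_a$ and projections $\pi_a:B_a\to\Gamma_a\subset\mathbb R^d$, with $d=2N$. Let $\vartheta_a$ be a subordinate smooth partition of unity on $\overline V$.

An *admissible disc* $\Gamma\subset V'$ is a $C^2$ graph over a $d$-ball of small fixed radius $2\rho$, tangent to the cone and with a fixed curvature bound. Its *core* is the part over the concentric ball of radius $\rho$. Let $J_k$ be the Jacobian of $f^k$ along the disc.

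Since $13.6>2\cdot3$, the graph transform preserves the curvature bound. The standard theory of dominated splittings (Hirsch et al., 1977; Araújo and Melbourne, 2019) gives $\varepsilon,\alpha>0$ with the following properties.

**(G1)** The points of $\Gamma$ whose orbits stay within $2\varepsilon$ of that of a given $u\in\Gamma$, up to time $k$, are mapped by $f^k$ into the core of one admissible disc.

**(G2)** If $\Gamma$ meets $\operatorname{supp}\vartheta_a$, the stable holonomy $H:\Gamma\to\Gamma_a$ is defined. The map $H$, its inverse and its Jacobian $\mathcal J$ are uniformly $C^\alpha$, and $\mathcal J$ is bounded away from zero. As $\beta\to0$, $H$ and $\mathcal J$ converge uniformly to the $C^1$ embedding $H_0=\pi_a|_\Gamma$ and its Jacobian.

A set is *$k$-separated* if any two of its points are at least $\varepsilon$ apart at some time $0\le i\le k$.

### Counting and transversality

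**Lemma 1.** *Let $N\ge1$, $\beta_n\to0$ and $k_n\to\infty$. Let $E_n$ be $k_n$-separated subsets of discs tangent to the cone, with $W_n=\sum_{E_n}J_{k_n}^{-1}\ge e^{-o(k_n)}$. Let $p_n$ be the probability on $E_n$ proportional to $J_{k_n}^{-1}$, and let $\nu_n=k_n^{-1}\sum_{i<k_n}f^i_*p_n$. Then $W_n=e^{o(k_n)}$, the entropy $\mathsf H(p_n)$ is $(N\lambda+o(1))k_n$, and every limit of $\nu_n$ has all its single-cell marginals equal to $\mu$.*

*Proof.* Pass to a subsequence with $\nu_n\to\nu$. The limit is $f_0$-invariant and lives on $\Lambda^N$. We have

$$\log W_n=\mathsf H(p_n)-\int\log J_{k_n}\,dp_n.$$

Tangent planes approach $E^{cu}$, so the integral divided by $k_n$ tends to $\int\log|\det Df_0|_{E^{cu}}|\,d\nu$.

Take a partition $P$ of diameter less than $\varepsilon$ with $\nu$-null boundaries. Misiurewicz's block inequality (Walters, 1982, proof of Thm. 9.10) gives, for each $q$,

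$$\mathsf H(p_n)\le\frac{k_n}{q}\,\mathsf H_{\nu_n}\Big(\bigvee_{i<q}f^{-i}P\Big)+O_q(1).$$

Since $f\to f_0$ uniformly, $\limsup\mathsf H(p_n)/k_n\le h_\nu(f_0)$. This is at most the sum of the entropies of the marginals.

Averaging a marginal along the flow changes neither its entropy nor its Jacobian integral. By (L2), $\limsup k_n^{-1}\log W_n\le0$, and the hypothesis forces equality in every cell. Thus each averaged marginal is $\mu$. Since $\mu$ is ergodic for $Z^{t_0}$, so is each marginal equal to $\mu$. The entropy statement follows. ∎

At $\beta=0$, let $A_u$ be the derivative at $u$ of $\pi_af_0^k:\Gamma_{a'}\to\Gamma_a$. Define

$$Q_k(s)=\sup_{a,a',w,\ |\xi|=1}\ \sum_{u:\ \pi_af_0^ku=w}|\det A_u|^{-1}\,|A_u^{\mathsf T}\xi|^{-2s}. \tag{6}$$

**Lemma 2.** *For every small $s>0$, $Q_k(s)\to0$ as $k\to\infty$.*

*Proof.* Let $q_k(s)$ be the same quantity for one cell. The sum factorizes over cells, and some cell's component of $\xi$ has length at least $N^{-1/2}$. Hence $Q_k(s)\le N^sq_k(s)q_k(0)^{N-1}$.

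We now work with one cell. By (G1) the points in (6) are $k$-separated, because an admissible disc meets a local stable leaf at most once. Also $|\det A_u|\asymp J_k(u)$. Lemma 1 gives $q_k(0)\le e^{o(k)}$.

It suffices to find $c>0$ such that, for large $k$, the points with $|A_u^{\mathsf T}\xi|\le e^{ck}$ have total weight $\sum J_k^{-1}\le e^{-ck}$. Indeed, $|A_u^{\mathsf T}\xi|\ge e^{-Ck}$ always, so then

$$q_k(s)\le e^{-2sck+o(k)}+Ce^{-ck+2sCk}.$$

Suppose there is no such $c$. Then there are sets $E_n$ as in Lemma 1 on which $|A_u^{\mathsf T}\xi|\le e^{o(k_n)}$.

*Step 1: the limiting direction.* Attach to $f_0^iu$ the covector $\xi_i=D(\pi_af_0^{k-i})^{\mathsf T}\xi$, where $k=k_n$. This lifts the orbits to the bundle of lines of covectors annihilating $E^s$. Let $\hat\nu$ be a limit of the lifted empirical measures. It is invariant and projects to $\mu$.

By Oseledets' theorem, $\hat\nu$ is a convex combination of measures on two invariant line fields. The annihilator of the flow direction has backward growth rate $\lambda$. The annihilator $e$ of the unstable direction has rate $0$. Our covectors have backward growth rate at most $0$, so $\hat\nu$ is carried by $e$.

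*Step 2: $e$ is determined by the future.* Take a fine, generically placed grid partition $P$. Its boundary then has $e^{-i}$-neighbourhoods of summable $\mu$-measure. Write $P_{[i,j]}$ for the itinerary between times $i$ and $j$.

The partition $P$ generates modulo $\mu$. By expansiveness, points with the same two-sided itinerary are of the form $p$ and $Z^\tau p$. If $p$ is generic, comparing visit frequencies gives $\mu(B\cap Z^{-\tau}B)=\mu(B)$ for every $B\in P$. Mixing then forces $\tau=0$.

Over each element of $P$, use one foliation box to express covector directions as angles. Let $X$ be a finite partition of the bundle according to this angle, with $\hat\nu$-null boundaries.

Two points of $E_n$ with the same $P_{[i,k]}$ lie on the same local stable leaf at time $i$, by backward induction from time $k$. The map $\pi_af_0^{k-i}$ is constant on leaves, so their covectors have the same angle. Thus $P_{[i,k]}$ determines the element $X_i$ of $X$ at time $i$.

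Apply the chain rule for entropy in blocks of length $L$, conditioning each block on the future. Replace the condition $P_{[i,k]}$ by the coarser $P_{[i,i+M]}\vee X_i$. Average over the $L$ positions of the blocks, and use concavity of conditional entropy in the measure. Letting $n\to\infty$ and then $M\to\infty$ gives

$$L\lambda\le\mathsf H_{\hat\nu}\big(P_{[-L,-1]}\mid P_{[0,\infty)}\vee X\big)\le\mathsf H_\mu\big(P_{[-L,-1]}\mid P_{[0,\infty)}\big)=L\lambda.$$

So $X$ is conditionally independent of the past, given the future. Past and future together determine the point, and hence $X$. Therefore $X$ is a function of the future alone. Refining $X$, the same holds for the angle of $e$.

*Step 3: contradiction.* In the model (L4), a typical point is specified by $\eta$, a past $\mathbf h=(h_1,h_2,\dots)$ of inverse branches, and the time $\tau$ since the section. Modulo $E^s$, its unstable direction is $d\tau=-S\,d\eta$, where

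$$S(\eta,\mathbf h)=\sum_{n\ge1}(r\circ h_n\circ\cdots\circ h_1)'(\eta).$$

The function $S$ is continuous. Given $\eta$, the law of $\mathbf h$ has full support.

By Borel–Cantelli, a typical point has the same forward itinerary as all nearby points of its stable leaf. Step 2 therefore makes $S(\eta,\cdot)$ constant on some cylinder $[h_1,\dots,h_n]$. Hence $S(\eta_0,\cdot)$ is constant for $\eta_0=h_n\circ\cdots\circ h_1(\eta)$.

The set of such $\eta_0$ is closed and invariant under all inverse branches, so it is all of $I$. Then $S(\eta)=(r\circ h)'(\eta)+h'(\eta)S(h\eta)$ for every branch $h$. A primitive $\chi$ of $S$ gives $r=\chi\circ F-\chi+\zeta$ with $\zeta$ constant on branches, contradicting (L4). ∎

### Norms and rare orbits

For small $s<\alpha/2$, the norm on $H^s(\mathbb R^d)$ is $\|\psi\|_s=\|\psi\|_{L^2}+[\psi]$, where

$$[\psi]^2=\int|\xi|^{2s}|\hat\psi|^2d\xi=\text{const}\iint\frac{|\psi(u)-\psi(v)|^2}{|u-v|^{d+2s}}\,du\,dv.$$

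The double integral gives three rules.

- **(S1)** For finitely many $C^\alpha$ multipliers, $\sum[m_i\psi]^2\le2\sup(\sum m_i^2)[\psi]^2+C'\|\psi\|_{L^2}^2$.
- **(S2)** If the supports overlap at most $K$ times, $[\sum\psi_i]^2\le2K\sum[\psi_i]^2$.
- **(S3)** A bi-Lipschitz change of variables near the support multiplies $[\psi]$ by at most a factor depending on the bi-Lipschitz constant, up to a multiple of $\|\psi\|_{L^2}$.

A *density* on $\Gamma$ is an $H^s$ function supported in the core. For a continuous function $g$ on $\overline{V'}$, put

$$\|g\|=\sup\Big\{\Big|\int_\Gamma g\psi\Big|:\ \Gamma\text{ admissible},\ \|\psi\|_s\le1\Big\}.$$

Cutting densities into boundedly many pieces gives $\|g\circ f\|\le C\|g\|$. It also gives $|\int_{\Gamma_a}g\psi|\le C\|g\|\|\psi\|_s$. For Lipschitz $v$, we have $\|vg\|\le C\|v\|_{\rm Lip}\|g\|$.

Let $|g|_*$ be the least $K$ such that $|g|\le K$ and

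$$|g(\Phi^tp)-g(\Phi^tp')|\le Ke^{-t}$$

for all $t\ge0$ and all $p,p'$ on a common local stable leaf. This norm is finite for Lipschitz functions. It does not increase under composition with the flow, and it is submultiplicative up to a factor $2$.

**Lemma 3.** *Let $\chi$ be a function on $\Gamma$ with $|\chi|\le1$ and $C^\alpha$ norm at most $e^{Ck}$, supported where $\ell_k\ge\frac23kt_0$. If $s$ and $\beta$ are small and $k$ is large, then for every density $\psi$,*

$$\Big|\int_\Gamma(g\circ f^k)\chi\psi\Big|\le Ce^{-ck}\|g\|\|\psi\|_s,\qquad\int_\Gamma|\chi\psi|\le Ce^{-ck}\|\psi\|_s.$$

*Proof.* There is $c>0$ such that every $k$-separated subset of $\{\ell_k\ge\frac23kt_0\}$ has $\sum J_k^{-1}\le e^{-4ck}$, for large $k$ and small $\beta$. Otherwise Lemma 1 would give a measure with marginals $\mu$ and $\int\ell\ge\frac23t_0$, contradicting (5).

Choose $u_1\in\operatorname{supp}\chi$ maximizing $J_k^{-1}$. Remove the points that stay $\varepsilon$-close to it up to time $k$, and repeat with what is left. This produces at most $e^{Ck}$ points $u_i$, which are $k$-separated. Put $w_i=J_k(u_i)^{-1}$.

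On an $e^{-Ck}$-neighbourhood of the $i$th removed set, $J_k^{-1}\le2w_i$ and (G1) applies. Take functions $\rho_i\ge0$ supported in these neighbourhoods, with Lipschitz constants at most $e^{Ck}$. Choose them so that $\sum\rho_i\le1$, with equality on $\operatorname{supp}\chi$. The image of $\rho_i\chi\psi$ under $f^k$ is a density $\psi_i$ on an admissible disc.

Consider the operator $\psi\mapsto(w_i^{-1/2}\psi_i)_i$. It has norm at most $C$ from $L^2$ to square-summable sequences in $L^2$, because $\sum\rho_i^2\le1$. With $H^{\alpha/2}$ in place of $L^2$, its norm is at most $e^{Ck}$. By interpolation its norm on $H^s$ is at most $Ce^{Csk}$. The Cauchy–Schwarz inequality gives

$$\sum_i\|\psi_i\|_s\le Ce^{Csk}\Big(\sum_iw_i\Big)^{1/2}\|\psi\|_s\le Ce^{-ck}\|\psi\|_s$$

for small $s$. Both claims follow. ∎

We now fix $s$ so that Lemmas 2 and 3 hold.

### A Lipschitz substitute for the holonomy

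For a large integer $k_0$, define the closed set

$$G=\{p:\ \ell_k(p)\le kt_0\text{ for all }k\ge k_0\}.$$

**Lemma 4.** *Fix $k_0$ and a small $\kappa>0$. For small $\beta$, each holonomy $H$ in (G2) agrees on $G\cap\Gamma$ with a map $\tilde H$ such that $\tilde H-H_0$ is $\kappa$-Lipschitz. Moreover, $\tilde H\to H_0$ uniformly as $\beta\to0$.*

*Proof.* Constants in this proof may depend on $k_0$. Take $p\in G\cap\Gamma$ and $q\in\Gamma$, and let $p'=Hp$ and $q'=Hq$. Put

$$d_j=f^jq-f^jp,\qquad d_j'=f^jq'-f^jp',\qquad e_j=d_j'-d_j,\qquad\delta=|d_0|+|d_0'|.$$

By (4), $|d_j|+|d'_j|\le C\delta e^{12.2t_0j}$. Also by (4), primed and unprimed points are within $Ce^{-13.6t_0j}$ of each other at time $j$.

Write $d_{j+1}=M_jd_j$ and $d'_{j+1}=M_j'd_j'$, where $M_j$ and $M_j'$ are the averages of $Df$ over the corresponding segments. Then

$$e_{j+1}-Df(f^jp')e_j=(M_j'-Df(f^jp'))e_j+(M_j'-M_j)d_j=O(\delta e^{-1.4t_0j}).$$

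Let $B_j$ be the map induced by $Df^j(p')$ modulo $E^s$, and denote classes modulo $E^s$ by a bar. Since $\ell_j(p')\le\ell_j(p)+C$, Eq. (5) gives $\|B_j^{-1}\|\le Ce^{t_0j}$.

The sequence $B_j^{-1}\bar e_j$ therefore tends to zero and has increments $O(\delta e^{-0.4t_0j})$. Summing the increments from $j=m$ and expanding $e_m$ to first order gives

$$\overline{d_0'}=B_m^{-1}\,\overline{Df^m(p)d_0}+O(\delta e^{-0.4t_0m})+O_m(\delta^2). \tag{7}$$

Passing to classes modulo $E^s$ is an isomorphism on the plane of $\Gamma_a$, with bounded inverse. One large value of $m$ in (7) shows that $|d_0'|\le C|d_0|$ for small $|d_0|$.

Given $\kappa'>0$, a larger $m$ then gives a radius $\delta_0$, independent of $p$, $\Gamma$ and $\beta$, and a linear map $L_p$, such that

$$|Hq-Hp-L_p(q-p)|\le\kappa'|q-p|\quad\text{for }|q-p|\le\delta_0.$$

After shrinking $\delta_0$, the same holds for $H_0$ with its derivative. Comparing the two estimates at scale $\delta_0$ gives

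$$\|L_p-DH_0(p)\|\le C\big(\kappa'+\sup|H-H_0|/\delta_0\big).$$

Choose $\kappa'$ and then $\beta$ small. Then $H-H_0$ is $\kappa$-Lipschitz on $G\cap\Gamma$ at distances below $\delta_0$. At larger distances this follows from its uniform smallness. Extend it by Kirszbraun's theorem, and compose with the projection onto the ball of radius $\sup|H-H_0|$. ∎

For small $\kappa$ the map $\tilde H$ is uniformly bi-Lipschitz. Given a density $\psi$ on $\Gamma$, define

$$\tilde\psi=(\psi/\mathcal J)\circ\tilde H^{-1},\qquad\text{so that}\qquad\|\tilde\psi\|_s\le C\|\psi\|_s.$$

Write $g_n=g\circ f^n$ and

$$\mathcal E_n(g)=\sum_{k=k_0}^ne^{-ck}\|g_{n-k}\|+e^{-cn}|g|_*.$$

**Lemma 5.** *With $C$ independent of $k_0$, for all small $\beta$,*

$$\Big|\int_\Gamma g_n\psi-\int_{\Gamma_a}g_n\tilde\psi\Big|\le C\,\mathcal E_n(g)\|\psi\|_s.$$

*Proof.* Let $\eta_k$ be the piecewise linear function of $\ell_k$ that equals $0$ below $\frac34kt_0$ and $1$ above $kt_0$. Put

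$$w=\prod_{k\ge k_0}(1-\eta_k),\qquad\chi_k=\eta_k\prod_{k_0\le i<k}(1-\eta_i).$$

Then $1-w=\sum_{k\ge k_0}\chi_k$, and $w$ vanishes outside $G$.

Apply Lemma 3 to each $\chi_k$, using its first bound for $k\le n$ and its second for $k>n$. This shows that $\int_\Gamma g_n(1-w)\psi$ is within the stated error.

For small $\beta$, the support of $\tilde\psi$ lies well inside $H(\Gamma)$. There the functions $\chi_k\circ H^{-1}$ also satisfy the hypotheses of Lemma 3, because $\ell_k$ changes by a bounded amount along local stable leaves. So $\int_{\Gamma_a}g_n(1-w\circ H^{-1})\tilde\psi$ is within the stated error too.

Finally, $H=\tilde H$ wherever $w\ne0$. Changing variables by $H$ gives

$$\int_{\Gamma_a}g_n\,(w\circ H^{-1})\,\tilde\psi=\int_\Gamma(g_n\circ H)\,w\psi.$$

Since $|g_n\circ H-g_n|\le e^{-nt_0}|g|_*$, the lemma follows. ∎

### Contraction

Let $\mathcal H$ be the space of families $\psi=(\psi_a)$ of $H^s$ functions on the $\Gamma_a$. Each $\psi_a$ is supported in a fixed, slightly smaller cube that contains all the holonomy images in its interior. Write $\langle g,\psi\rangle=\sum_a\int_{\Gamma_a}g\psi_a$.

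**Lemma 6.** *There is an integer $T$ with the following property. For each $\delta>0$ there is an integer $m$ such that, for every large $k_0$ and all sufficiently small $\beta$, some operator $\mathcal L$ on $\mathcal H$ satisfies*

$$|\langle g_{n+T},\psi\rangle-\langle g_n,\mathcal L\psi\rangle|\le C_T\,\mathcal E_n(g)\|\psi\|_s, \tag{8}$$

$$\|\mathcal L^m\psi\|_s\le\delta\|\psi\|_s\quad\text{whenever }\langle1,\psi\rangle=0. \tag{9}$$

*The constant $C_T$ and the bound on the norm of $\mathcal L$ do not depend on $k_0$ or $\beta$.*

*Proof.* Take a smooth partition of unity $\rho_i$ on the cubes, with bounded overlap and with mesh very small in terms of $T$. Push each piece $\rho_i(\vartheta_a\circ f^T)\psi$ forward by $f^T$, and transport it to $\Gamma_a$ by Lemma 5. Summing the pieces defines

$$(\mathcal L\psi)_a=\sum_i\Big(\frac{\rho_i\,(\vartheta_a\circ f^T)\,\psi}{J_T\,(\mathcal J\circ f^T)}\Big)\circ F_{ai}^{-1},\qquad F_{ai}=\tilde H\circ f^T,$$

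and proves (8). At $\beta=0$ we take $\tilde H=H_0$ and call the operator $\mathcal L_0$. It is positive and preserves integrals, so it is a contraction on $L^1$.

*Step 1: high frequencies.* Take a much finer smooth partition of unity $\zeta_l$ on $\Gamma_a$, with bounded overlap, and choose a point $w_l\in\operatorname{supp}\zeta_l$. Take $\kappa$ and $\beta$ small in terms of $T$.

Each piece $i$ contributing to $\zeta_l(\mathcal L\psi)_a$ lies next to a solution $u$ of $\pi_af_0^Tu=w_l$. Each solution serves boundedly many pieces. With $A_i=A_u$, the map $A_i^{-1}F_{ai}$ is bi-Lipschitz with constant $2$ near $\operatorname{supp}\rho_i$. We can therefore write

$$\zeta_l(\mathcal L\psi)_a=\sum_i|\det A_i|^{-1}\,h_{ail}\circ A_i^{-1},\qquad h_{ail}=(m_{ail}\psi)\circ F_{ai}^{-1}\circ A_i.$$

Here the $m_{ail}$ are $C^\alpha$ multipliers with

$$0\le m_{ail}\le2\rho_i\,(\vartheta_a\circ f^T)(\zeta_l\circ F_{ai}).$$

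Their sum over $a,i,l$ is at most $2$. Rules (S1) and (S3) give

$$\sum_{a,i,l}[h_{ail}]^2\le C[\psi]^2+C_T\|\psi\|_{L^2}^2,$$

with $C$ independent of $T$.

The Fourier transform of $\zeta_l(\mathcal L\psi)_a$ is $\sum_i\hat h_{ail}(A_i^{\mathsf T}\xi)$. By the Cauchy–Schwarz inequality and (6),

$$|\xi|^{2s}\Big|\sum_i\hat h_{ail}(A_i^{\mathsf T}\xi)\Big|^2\le CQ_T(s)\sum_i|\det A_i|\,|A_i^{\mathsf T}\xi|^{2s}\,|\hat h_{ail}(A_i^{\mathsf T}\xi)|^2.$$

Integrate in $\xi$, and sum over $l$ using (S2). The result is

$$[\mathcal L\psi]^2\le CQ_T(s)[\psi]^2+C_T\|\psi\|_{L^2}^2.$$

Fix $T$ large by Lemma 2. Since $\mathcal H$ embeds compactly in $L^2$, we can trade the $L^2$ norm for a small multiple of $\|\psi\|_s$ plus a multiple of the $L^1$ norm. This gives

$$\|\mathcal L\psi\|_s\le\tfrac12\|\psi\|_s+C_T\|\psi\|_{L^1}. \tag{10}$$

*Step 2: the uncoupled operator.* First, any integrable density on $\Gamma_a$ converges weakly under $f_0^n$ to its integral times $\mu^{\otimes N}$.

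To see this for one cell, note that almost every point of the square enters a flow box over the section of (L4), by (L2) and (L3). Split the density according to a rational entry time. Each part has the same projection along stable leaves as some measure absolutely continuous with respect to $\mu$, so mixing applies. For $N$ cells, approximate the density in $L^1$ by sums of products.

The dual of $\mathcal L_0$ is

$$Mv=\Big(\sum_a\vartheta_a\cdot v\circ\pi_a\Big)\circ f_0^T.$$

It turns any continuous family on the cubes into a continuous function on $V'$. Let $\operatorname{osc}v$ be the largest variation of $v$ on a local stable leaf. For $p,p'$ on such a leaf, with images $q,q'$ under $f_0^T$,

$$Mv(p)-Mv(p')=\sum_a\big(\vartheta_a(q)-\vartheta_a(q')\big)\big(v(\pi_aq)-v(q)\big).$$

Hence $\operatorname{osc}Mv\le\frac12\operatorname{osc}v$, provided $T$ was chosen large. Also $|Mv-v\circ f_0^T|\le\operatorname{osc}v$. Therefore

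$$|M^{i+n}v-(M^iv)\circ f_0^{nT}|\le2^{1-i}\operatorname{osc}v.$$

Letting $n\to\infty$ and then $i\to\infty$ shows that $\mathcal L_0^n\psi\to0$ weakly when $\langle1,\psi\rangle=0$. By (10) this sequence is bounded in $\mathcal H$, so it tends to zero in $L^1$. The convergence is uniform on the unit ball of such $\psi$, since that ball is compact in $L^1$.

*Step 3: perturbation.* The operators $\mathcal L$ are uniformly bounded on $L^2$. As $\beta\to0$ they converge to $\mathcal L_0$ on smooth functions, by (G2) and Lemma 4. By compactness, $\mathcal L\to\mathcal L_0$ in norm from $\mathcal H$ to $L^1$, and likewise for each fixed power. Iterating (10) gives

$$\|\mathcal L^m\psi\|_s\le2^{-m}\|\psi\|_s+C_T\sum_{i<m}2^{i+1-m}\|\mathcal L^i\psi\|_{L^1}.$$

Choose $m$ by Step 2, and then $\beta$ small. This proves (9). ∎

**Proposition.** *There are $\gamma,\beta_0>0$ such that for $\beta\le\beta_0$ some invariant probability $\mu_\beta$ satisfies*

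$$\|g\circ f^n-\mu_\beta(g)\|\le Ce^{-\gamma n}|g|_*. \tag{11}$$

*Proof.* Fix $\psi_*\in\mathcal H$ with integral $1$. Put $\bar g_n=\langle g_n,\psi_*\rangle$ and $\epsilon_n=\|g_n-\bar g_n\|$. Then

$$\epsilon_{n+1}+|\bar g_{n+1}-\bar g_n|\le C\|g_{n+1}-\bar g_n\|\le C'\epsilon_n. \tag{12}$$

In particular, $\|g_i-\bar g_l\|\le C\sum\epsilon_j$, where $j$ runs between $i$ and $l$.

Let $n\ge mT$, and let $\psi$ be a density of norm $1$ on an admissible disc. Push it forward once and apply Lemma 5. This gives $\psi'\in\mathcal H$, with $\|\psi'\|_s\le C$, such that

$$\int_\Gamma(g_{n+1}-\bar g_n)\psi=\langle g_n-\bar g_n,\psi'\rangle+O\big(\mathcal E_n(g-\bar g_n)\big).$$

The main term equals $\langle g_n-\bar g_{n-mT},\psi''\rangle$, where $\psi''=\psi'-\langle1,\psi'\rangle\psi_*$ has integral zero. Apply (8) $m$ times to the function $g-\bar g_{n-mT}$, and then apply (9). With (12), this yields

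$$\epsilon_{n+1}\le C\delta\,\epsilon_{n-mT}+C_m\sum_{k\ge k_0}e^{-ck}\sum_{j=\max(0,\,n-k-mT)}^{n}\epsilon_j+C_me^{-cn}|g|_*.$$

Here $C$ does not depend on $\delta$, and $C_m$ does not depend on $k_0$. Choose the constants in this order:

1. $\delta$ with $C\delta\le1/8$, which fixes $m$.
2. $\gamma\le c/2$ with $e^{\gamma(mT+1)}\le2$.
3. $k_0$ with $C_m\sum_{k\ge k_0}(k+mT+1)e^{-ck/2}\le1/8$.
4. $\beta_0$ so that Lemmas 3–6 hold.

Suppose $\epsilon_j\le Ke^{-\gamma j}$ for $j\le n$. The first two terms then add up to at most $\frac12Ke^{-\gamma(n+1)}$. So the bound persists if $K$ is a large enough multiple of $|g|_*$. By (12), $\bar g_n$ converges exponentially to a limit $\mu_\beta(g)$, and (11) holds.

Any smooth compactly supported probability $\mathsf m$ on $V$ is a superposition of densities on flat admissible discs. Thus $|\int g\,d\mathsf m|\le C\|g\|$, and $\mu_\beta$ is the weak limit of $f^n_*\mathsf m$. The limit is the same for $\Phi^\tau_*\mathsf m$, so $\mu_\beta$ is invariant under the flow. ∎

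### Proof of the Theorem

Let $|g|_*\le1$. For every $n$, Eq. (11) gives

$$|\mu_\beta(g)|\le C^{n+1}\|g\|+Ce^{-\gamma n},\qquad\|g_n\|\le\min\big\{C^n\|g\|,\ C|\mu_\beta(g)|+Ce^{-\gamma n}\big\}.$$

Optimizing in $n$, there is $\varkappa>0$ with

$$|\mu_\beta(g)|+\sup_n\|g_n\|\le C\|g\|^{\varkappa}. \tag{13}$$

Take Lipschitz functions $v_1,\dots,v_q$, times $n_1\le\dots\le n_q$, and an index $l<q$. The product

$$g=\prod_{i>l}v_i\circ f^{n_i-n_{l+1}}$$

has $|g|_*$ bounded independently of the times. By (11), the function $(g-\mu_\beta(g))\circ f^{n_{l+1}-n_l}$ is exponentially small in the norm $\|\cdot\|$.

Multiply it by $v_l$, compose with $f^{n_l-n_{l-1}}$, multiply by $v_{l-1}$, and continue, using (13) at each composition. For averages with respect to $\mu_\beta$ or $\mathsf m$, this gives

$$\Big|\Big\langle\prod_{i\le q}v_i\circ f^{n_i}\Big\rangle-\Big\langle\prod_{i\le l}v_i\circ f^{n_i}\Big\rangle\Big\langle\prod_{i>l}v_i\circ f^{n_i}\Big\rangle\Big|\le C_q\,e^{-\gamma_q(n_{l+1}-n_l)}. \tag{14}$$

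*Part (a).* The case $q=2$, with $v_2$ composed with $\Phi^\tau$ for $0\le\tau<t_0$, gives exponential decay of correlations. It also shows that Birkhoff sums have variance $O(n)$ under $\mathsf m$. Borel–Cantelli along the squares then gives almost sure convergence of time averages.

*Parts (b) and (c).* The increment $\omega_j=\theta_j(t_0)-\theta_j(0)$ is a smooth function of the initial condition. Put

$$\Omega=\frac{\mu_\beta(\omega_j)}{t_0},\qquad\mathsf C_{jk}=\frac1{t_0}\sum_{n\in\mathbb Z}\operatorname{Cov}_{\mu_\beta}(\omega_j,\ \omega_k\circ f^n).$$

Since $\mu_\beta$ is unique, it is invariant under rotation of the ring. So $\Omega$ is independent of $j$, and $\mathsf C$ is circulant.

By (11) and (14), the sums $\sum_{i<n}(\omega_j-\Omega t_0)\circ f^i$ have mean $O(1)$ and covariance $nt_0\mathsf C+O(1)$ under $\mathsf m$. Replacing $\theta_j$ by $\phi_j$ changes them by bounded amounts. This gives the formula in (c).

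We now use the method of cumulants (compare Björklund and Gorodnik, 2020). By (14), a joint cumulant of order $q$ is exponentially small in the largest gap between its times. Cumulants of sums of length $n$ are therefore $O(n)$. After scaling by $n^{-1/2}$, those of order at least three vanish in the limit. Covariances between disjoint time intervals vanish as well.

The finite-dimensional distributions thus converge to those of the Brownian motion. Fourth moments of increments of length $n$ are $O(n^2)$, which gives tightness. Approximation in $L^1$ extends the limit to every absolutely continuous initial distribution.

The estimates are uniform in $\beta$, so $\mu_\beta$, $\Omega$ and $\mathsf C$ are continuous at $\beta=0$. There the cells are independent, and $\mathsf C$ is $D_0$ times the identity. Also $\Omega>0$ there, because $\Sigma$ meets the support of $\mu$.

Suppose $D_0=0$. Exponential decay of correlations then makes $\theta(t)-\theta(0)-\Omega t$ bounded in $L^2(\mu)$. A bounded cocycle in Hilbert space is a coboundary, so it equals $\chi\circ Z^t-\chi$ for some $\chi\in L^2(\mu)$. Then $e^{2\pi i(\theta-\chi)}$ is an eigenfunction of the flow with frequency $\Omega\ne0$, contradicting mixing. Hence $D_0>0$. After shrinking $\beta_0$, $\mathsf C$ is positive definite and $\Omega>0$.

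*Part (d).* A combination $\sum n_j\phi_j$ with $\sum n_j\ne0$ grows linearly, by (a). Suppose a nontrivial combination with $\sum n_j=0$ were bounded above on a set of positive volume. Apply (b) to normalized volume on that set. The limit would be a nondegenerate centred Gaussian that is never positive, which is impossible. The same argument applies to lower bounds. ∎

## 4. Discussion

At weak coupling, the law (1) is a consequence of the deterministic equations (2). It holds for every pair of cells and every ring size. The absence of drift comes from the uniqueness of $\mu_\beta$ together with the symmetry of the ring. By part (d), phase synchronization cannot be observed in $V$ for $\beta\le\beta_0$, even in narrow parameter windows.

The random walk of Pazó et al. is recovered on large scales. Record a jump whenever $\phi_j-\phi_k$ has moved by $L$ since the previous record. By part (b), as $L\to\infty$ the signs of successive jumps become independent and equally likely. The waiting times divided by $L^2$ converge in law to independent Brownian exit times with mean $1/(2D_{jk})$. This is their relation $D=1/(2\langle\tau\rangle)$, with lengths measured in units of $L$. We do not claim it for $L=1$.

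Apart from the symmetry, only the smoothness and smallness of the coupling were used. Parts (a) and (b) therefore hold for any finite network of classical Lorenz cells with a smooth weak coupling. The frequencies may then depend on the cell, and $\mathsf C$ need not be circulant.

The result has two limits. First, $\beta_0$ comes from compactness arguments and may depend on $N$. Nothing is proved for the range $0.75<\beta\le1$ simulated by Pazó et al., where the jumps interrupt a chaotic rotating wave. Second, our phase counts crossings of a transverse section. Their count of maxima of $x$ does not define such a section on the uncoupled attractor, and it is not covered.

## References

Araújo, V. and Melbourne, I. [2016] "Exponential decay of correlations for nonuniformly hyperbolic flows with a $C^{1+\alpha}$ stable foliation, including the classical Lorenz attractor". *Ann. Henri Poincaré* **17**, 2975–3004.

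Araújo, V. and Melbourne, I. [2017] "Existence and smoothness of the stable foliation for sectional hyperbolic attractors". *Bull. London Math. Soc.* **49**, 351–367.

Araújo, V. and Melbourne, I. [2019] "Mixing properties and statistical limit theorems for singular hyperbolic flows without a smooth stable foliation". *Adv. Math.* **349**, 212–245.

Araújo, V., Melbourne, I. and Varandas, P. [2015] "Rapid mixing for the Lorenz attractor and statistical limit laws for their time-1 maps". *Commun. Math. Phys.* **340**, 901–938.

Araújo, V., Pacifico, M.J., Pujals, E. and Viana, M. [2009] "Singular-hyperbolic attractors are chaotic". *Trans. Amer. Math. Soc.* **361**, 2431–2485.

Björklund, M. and Gorodnik, A. [2020] "Central limit theorems for group actions which are exponentially mixing of all orders". *J. Anal. Math.* **141**, 457–482.

Dolgopyat, D. and Liverani, C. [2011] "Energy transfer in a fast-slow Hamiltonian system". *Commun. Math. Phys.* **308**, 201–225.

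Gouëzel, S. and Liverani, C. [2006] "Banach spaces adapted to Anosov systems". *Ergod. Th. Dynam. Sys.* **26**, 189–217.

Hirsch, M., Pugh, C. and Shub, M. [1977] *Invariant Manifolds*. Lecture Notes in Math. **583**, Springer.

Holland, M. and Melbourne, I. [2007] "Central limit theorems and invariance principles for Lorenz attractors". *J. London Math. Soc.* **76**, 345–364.

Keller, G. and Liverani, C. [1999] "Stability of the spectrum for transfer operators". *Ann. Scuola Norm. Sup. Pisa* **28**, 141–152.

Ledrappier, F. [1986] "Positivity of the exponent for stationary sequences of matrices". Lecture Notes in Math. **1186**, 56–73.

Leplaideur, R. and Yang, D. [2017] "SRB measures for higher dimensional singular partially hyperbolic attractors". *Ann. Inst. Fourier* **67**, 2703–2717.

Luzzatto, S., Melbourne, I. and Paccaut, F. [2005] "The Lorenz attractor is mixing". *Commun. Math. Phys.* **260**, 393–401.

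Morales, C.A., Pacifico, M.J. and Pujals, E.R. [2004] "Robust transitive singular sets for 3-flows are partially hyperbolic attractors or repellers". *Ann. Math.* **160**, 375–432.

Park, E.-H., Zaks, M.A. and Kurths, J. [1999] "Phase synchronization in the forced Lorenz system". *Phys. Rev. E* **60**, 6627–6638.

Pazó, D., Mariño, I.P., Pérez-Villar, V. and Pérez-Muñuzuri, V. [2000] "Transition to chaotic phase synchronization through random phase jumps". *Int. J. Bifurcation and Chaos* **10**, 2533–2539.

Pikovsky, A., Rosenblum, M., Osipov, G. and Kurths, J. [1997] "Phase synchronization of chaotic oscillators by external driving". *Physica D* **104**, 219–238.

Rosenblum, M.G., Pikovsky, A.S. and Kurths, J. [1996] "Phase synchronization of chaotic oscillators". *Phys. Rev. Lett.* **76**, 1804–1807.

Sturman, R. and Stark, J. [2000] "Semi-uniform ergodic theorems and applications to forced systems". *Nonlinearity* **13**, 113–143.

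Tsujii, M. [2022] "Virtually expanding dynamics". arXiv:2203.16103.

Tsujii, M. and Zhang, Z. [2026] "Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow". arXiv:2604.18891.

Tucker, W. [2002] "A rigorous ODE solver and Smale's 14th problem". *Found. Comput. Math.* **2**, 53–117.

Walters, P. [1982] *An Introduction to Ergodic Theory*. Springer.

Zhao, L., Lai, Y.-C., Wang, R. and Gao, J.-Y. [2004] "Limits to chaotic phase synchronization". *Europhys. Lett.* **66**, 324–330.
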